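# The inviscid limit near a curved analytic wall in two and three dimensions, uniformly in the slip length

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the short-time inviscid limit of the incompressible Navier–Stokes equations in every two- or three-dimensional domain with compact analytic boundary, for data that are conormally analytic only near the boundary. The existence time and the estimates are uniform in the slip length $\ell\in[0,\infty]$. In particular they cover the critical Navier condition $\ell=\nu$ and the no-slip condition. We obtain the optimal $L^2$ rate $\min\{(\nu t)^{1/4},(1+\ell^{-1})(\nu t)^{3/4}\}$ and pointwise boundary-layer bounds for the vorticity. The proof replaces Green functions by a uniform bound in $B^{1/2}_{2,1}$ for the Stokes semigroup under complex Lipschitz deformations of the domain.

## 1. Introduction

We consider
$$
\begin{gathered}
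\partial_tu+u\cdot\nabla u+\nabla q=\nu\Delta u,\qquad \operatorname{div}u=0\quad\text{in }\Omega,\\
u\cdot n=0,\qquad (u-2\ell\,Du\,n)_{\rm tan}=0\quad\text{on }\partial\Omega .
\end{gathered}\tag{1.1}
$$
Here $n$ is the inward normal and $Du$ is the symmetric gradient. The value $\ell=0$ is no-slip and $\ell=\infty$ is free slip. On a half-plane the condition reads $u_1=\ell\,\partial_yu_1$.

### Previous results

*Subcritical slip.* For fixed $\ell>0$ the limit holds for Sobolev data, with $L^2$ rate $\nu^{3/4}$ (Iftimie–Sueur [8]; see also Masmoudi–Rousset [12]). For $\ell=\nu^\beta$ with $\beta<1$, the energy method gives the rate $\nu^{(1-\beta)/2}$ (Paddick [16]). For $\beta\le1/2$, Tao–Wang–Zhang [18] justify boundary-layer expansions in the half-space for analytic or Gevrey data.

*Critical slip.* For $\ell=\nu$ the energy method fails. Trinh Nguyen [13] proved convergence at rate $(\nu t)^{1/4}+\sqrt\nu$, together with a pointwise vorticity bound. His result is on $\mathbb T\times\mathbb R_+$, for data analytic in the whole domain. It is still the result quoted for this case in the recent paper [6].

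*No slip.* In the half-space the limit is known for analytic data (Sammartino–Caflisch [17], Nguyen–Nguyen [14]) and for vorticity supported away from the wall (Maekawa [11]). It is also known there for data analytic only near the wall (Kukavica–Vicol–Wang [10] in 2D, F. Wang [20] in 3D). Curved walls have been treated in two dimensions by C. Wang–Y. Wang [19], Bardos–Nguyen–Nguyen–Titi [2] and Nguyen–Nguyen [15].

### Setting

Let $d\in\{2,3\}$ and $\mathbb M=\mathbb T^k\times\mathbb R^{d-k}$, with $0\le k\le d$ and arbitrary periods. Let $\Omega\subset\mathbb M$ be a smooth domain with nonempty, compact, real-analytic boundary. This includes bounded domains, exterior domains, periodic channels and $\mathbb T^{d-1}\times\mathbb R_+$. Put
$$y=\operatorname{dist}(x,\partial\Omega),\quad n=\nabla y,\quad \partial_y=n\cdot\nabla,\quad \Omega_r=\{0<y<r\},\quad \Omega^r=\{y>r\}.$$
Dilating $x,t,\nu,\ell$ by a common factor, we assume that normal coordinates $(\sigma,y)$ are valid for $y\le10$. The numerical widths below are therefore only a normalization.

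Fix a smooth $\eta(y)$ equal to $1$ for $y\le5$ and to $0$ for $y\ge6$. The conormal fields are
$$Z_0=\eta\,y\,\partial_y,\qquad Z_j=\partial_j-\eta\,n_j\partial_y\quad(1\le j\le d).$$
For a word $\alpha=(\alpha_1,\dots,\alpha_k)$ in the letters $0,\dots,d$, write $Z^\alpha=Z_{\alpha_1}\cdots Z_{\alpha_k}$ and $|\alpha|=k$.

We write $\|\cdot\|$ and $\|\cdot\|_1$ for the norms of $L^2(\Omega)$ and $H^1(\Omega)$. Let $H$ be the space of divergence-free $L^2$ fields tangent to $\partial\Omega$. Let $B=B^{1/2}_{2,1}=(L^2,H^1)_{1/2,1}$, with norm
$$\|f\|_B=\|f\|+\int_0^1\inf_{g\in H^1}\big(\|f-g\|+r\|g\|_1\big)\,r^{-3/2}\,dr. \tag{1.2}$$
Our hypothesis on a real field $u_0\in H$ is
$$\|Z^\alpha u_0\|_{B(\Omega_4)}\le MK^{|\alpha|}|\alpha|!\quad\text{for all }\alpha,\qquad \|u_0\|_{H^{d+3}(\Omega^3)}\le M. \tag{A}$$

After dilation, (A) holds for every $u_0\in H\cap H^{d+3}$ that is analytic near $\partial\Omega$. No compatibility with the viscous boundary condition is needed. The data may also depend on $\nu$ and contain boundary layers: Section 8 shows that the data of [13] satisfy (A) uniformly in $\nu$.

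Let $V=H\cap H^1$ if $\ell>0$, and $V=H\cap H^1_0$ if $\ell=0$. Let $A$ be the Stokes operator associated with the form
$$a(v,w)=2\int_\Omega Dv:Dw+\ell^{-1}\int_{\partial\Omega}v\cdot w\qquad(v,w\in V).$$
Boundary terms are omitted when $\ell=0$. A *solution* of (1.1) is a bounded weak solution in $C([0,T];H)\cap L^2(0,T;V)$. Such solutions are unique, by the energy estimate for a difference.

### Results

**Theorem 1 (uniform existence).** There are $T\in(0,1]$ and constants $C,C_\alpha$, depending only on $\Omega,K,M$, with the following property. For all $\nu\in(0,1]$, all $\ell\in[0,\infty]$ and all $u_0$ satisfying (A), problem (1.1) has a solution on $[0,T]$, and
$$\sum_{|\alpha|\le d+1}\|Z^\alpha u(t)\|_B+\|u(t)\|_{H^{d+3}(\Omega^{3/4})}\le C.$$
Moreover, on $\Omega_1$,
$$|Z^\alpha u|\le C_\alpha\ \text{ for all }\alpha,\qquad |u\cdot n|\le Cy,\qquad |\nabla u|\le\frac{C}{y+\sqrt{\nu t}}. \tag{1.3}$$

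Set $\mathcal E_\ell(\tau)=\min\{\tau^{1/4},(1+\ell^{-1})\tau^{3/4}\}$, with $\mathcal E_0(\tau)=\tau^{1/4}$.

**Theorem 2 (inviscid limit).** Let $u_0$ and $u_0^E$ satisfy (A), and let $\|\nabla u^E_0\|_{L^\infty}\le M$. Then the Euler equations have a spatially Lipschitz solution $u^E\in C([0,T];H)$ with datum $u_0^E$. The following hold for $t\le T$, with constants independent of $\nu$ and $\ell$.

1. We have
$$\|u(t)-u^E(t)\|\le C\|u_0-u_0^E\|+C(\nu t)^{1/4}.$$
Hence, if $u_0\to u_0^E$ in $L^2$ as $\nu\to0$, then $u\to u^E$ in $L^\infty(0,T;L^p)$ for $2\le p<\infty$, uniformly in $\ell$.

2. If $u^E\in W^{1,\infty}(0,T;H^3(\Omega))$, then, with $C$ depending also on this norm,
$$\|u(t)-u^E(t)\|\le C\|u_0-u_0^E\|+C\mathcal E_\ell(\nu t).$$
If in addition $u_0=u_0^E$ and $\ell>0$, then
$$\|u(t)-u^E(t)\|_{L^\infty}\le C\big((1+\ell^{-1})\sqrt{\nu t}\big)^{2/(d+2)}.$$

3. The rate $\mathcal E_\ell$ is optimal for every $\ell$. On $\mathbb T^{d-1}\times\mathbb R_+$ with $u_0=u_0^E=e^{-y}e_1$, and for small $\nu t$,
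$$\|u(t)-u^E(t)\|\ge c\,\mathcal E_\ell(\nu t),\qquad \|u(t)-u^E(t)\|_{L^\infty}\ge c\min\{1,\sqrt{\nu t}/\ell\}.$$

**Theorem 3 (vorticity).** Let $\omega=\nabla u-(\nabla u)^T$, $\delta=\sqrt\nu$ and $p\ge0$. In Theorem 1, assume also that $|\omega_0|\le M\big(1+\delta^{-1}(1+y/\delta)^{-p}\big)$ on $\Omega_1$. Then, on $(0,T]\times\Omega$ and uniformly in $\nu$ and $\ell$,
$$|\omega|\le C\Big(1+\delta^{-1}(1+y/\delta)^{-p}+(\nu t)^{-1/2}e^{-cy^2/(\nu t)}\Big).$$

### What is new

The inviscid limit theorem of [13] is the special case of Theorem 2(1) with $d=2$, a flat wall, $\ell=\nu$ and globally analytic data. Theorem 3 extends the pointwise bound of [13] near the wall and replaces its algebraic initial layer by a Gaussian one. We neither assume nor prove exponential decay at infinity.

To our knowledge the following are new.

- The inviscid limit at a general curved analytic wall in three dimensions. This is new even for the no-slip condition.
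- The critical-slip limit for curved walls, in three dimensions, or for data analytic only near the wall.
- Estimates uniform over all $\ell\in[0,\infty]$, including $0<\ell\ll\nu$, with the optimal rate throughout. For $\ell=\nu^\beta$, $\beta\ge0$, this rate is $\nu^{\max(1/4,\,3/4-\beta)}$.

The result remains local in time and still requires analyticity near the wall.

### Method

We encode analyticity as holomorphic dependence on a deformation of the domain. This idea is related to Angenent's parameter trick [1] and to shape holomorphy [5]. The deformed Stokes problem is solved by the Lax–Milgram lemma, which is insensitive to curvature and to $\ell$. The space $B$ is accessible to such $L^2$ methods, and a boundary layer has size $O(1)$ in $B$ whatever its thickness.

We also use a corrector in the spirit of Kato [9], the shrinking analytic collar of [10], and the weighted Cauchy–Kovalevskaya norm of [4], as in [13, 14].

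## 2. Preliminaries

Constants in $\lesssim$ never depend on $\nu$ or $\ell$. Function spaces are complexified and dot products are bilinear. Fix a smooth $\chi(y)$ equal to $1$ for $y\le1/2$ and to $0$ for $y\ge3/4$. We use four standard facts.

**(F1) Interpolation** [3, Ch. 3]. Put $[f]=(\|f\|\,\|f\|_1)^{1/2}$. Then $\|f\|_B\lesssim[f]$, and every $f\in B$ is a sum $\sum f_i$ with $\sum[f_i]\lesssim\|f\|_B$. So a linear or bilinear estimate in terms of $[\,\cdot\,]$ extends to $B$.

Operators bounded on $L^2$ and $H^1$ are bounded on $B$. This covers multiplication by bounded Lipschitz functions and bi-Lipschitz changes of variables. The norm (1.2) is weakly lower semicontinuous in $L^2$. Finally, the trace inequality gives $\|f\|_{L^2(\{y=r\})}\lesssim[f]$ for $0\le r\le1$.

**(F2) Helmholtz projections.** Let $P$ be the orthogonal projection onto $H$, and $Q=I-P$. Both are bounded on $H^1$ and $H^2$, and
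$$\|Pg\|_1\lesssim\|g\|+\|g\|_{H^1(\Omega_1)}+\|\operatorname{curl}g\|,\qquad \|Qg\|_1\lesssim\|g\|+\|g\|_{H^1(\Omega_1)}+\|\operatorname{div}g\|.$$
These follow from local regularity for the Neumann problem and the interior div–curl estimate.

**(F3) Korn's inequality.** $\|v\|_1\lesssim\|v\|+\|Dv\|$.

**(F4) Bogovskiĭ's operator** [7, §III.3]. On a bounded smooth domain, the divergence has a bounded right inverse $\mathcal B$ from mean-zero $L^2$ functions to $H_0^1$. It satisfies $\|\mathcal B\operatorname{div}g\|\lesssim\|g\|$ whenever $g,\operatorname{div}g\in L^2$ and $g$ has zero normal trace.

Apply (F4) on each component of $\Omega_8$. By density, $\mathcal R=\mathcal B\operatorname{div}$ extends to a bounded operator on $L^2(\Omega_8)$. After extension by zero, $g-\mathcal Rg\in H$. For $g$ as in (F4), we have $\mathcal Rg\in H^1_0$ and $\|\mathcal Rg\|_1\lesssim\|\operatorname{div}g\|$.

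**Lemma 2.1.** For $g\in H\cap H^1$ and $0<r\le1$ there is $k\in H\cap H^1$ with $g-k\in H_0^1$ and
$$\|k\|+r\|k\|_1\lesssim r^{1/2}[g]+r\|g\|_1.$$

*Proof.* Take $k=(I-\mathcal R)(\chi(y/r)g)$ and use $\|g\|_{L^2(\Omega_r)}\lesssim r^{1/2}[g]$. ∎

Let $\|f\|_{B^i}$ be the sum of $\|Z^\alpha f\|_B$ over words of length at most $i$ that do not contain the letter $0$.

**Lemma 2.2.** We have $\|g\|_{L^\infty}\lesssim\|g\|_{B^{d-1}}$. If $i+j\ge d-1$, then $\|fg\|_B\lesssim\|f\|_{B^i}\|g\|_{B^j}$.

*Proof.* By a partition of unity, normal coordinates and even reflection, we may work on $\mathbb R^d$ or $\mathbb M$. We use coordinates $(x',x_d)$ in which the norms control derivatives in $x'$. Let $\Pi_q$ be the Fourier projection onto $2^q\le1+|\xi'|<2^{q+1}$, and let $\Lambda=2^{q(d-1)/2}$.

Let $f,g\in H^1$ with $g=\Pi_qg$. Bernstein's inequality in $x'$ and the bound $\|f\|_{L^\infty_{x_d}L^2_{x'}}\lesssim[f]$ give $\|g\|_{L^\infty}\lesssim\Lambda[g]$ and
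$$\|fg\|\lesssim\Lambda\min\{\|f\|[g],\,[f]\|g\|\},\qquad \|fg\|_1\lesssim\Lambda\big(\|f\|_1[g]+[f]\|g\|_1\big).$$
Hence $[fg]\lesssim\Lambda[f][g]$. By (F1), for all $f,g\in B$,
$$\|\Pi_qg\|_{L^\infty}\lesssim\Lambda\|\Pi_qg\|_B,\qquad \|f\,\Pi_qg\|_B\lesssim\Lambda\|f\|_B\|\Pi_qg\|_B.$$

Since $\|\Pi_qg\|_B\lesssim2^{-jq}\|g\|_{B^j}$, summing in $q$ proves the embedding and the case $(i,j)=(0,d-1)$. Up to symmetry, only the case $d=3$, $i=j=1$ remains. There we decompose both factors and use $\sum_{q,q'}2^{\min(q,q')-q-q'}<\infty$. ∎

## 3. The Stokes problem under complex deformations

Let $\mathcal D$ be the Banach space of bounded Lipschitz maps $\varphi:\overline\Omega\to\mathbb C^d$ that are $C^2$ on $\overline{\Omega_1}$ and locally constant on $\Omega^7$. Call $\varphi$ *geometric* if it is real and $\Phi=\mathrm{id}+\varphi$ is a bi-Lipschitz map of $\overline\Omega$ onto itself.

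An operator $\mathcal K:Y\to Y'$ is *deformable with bound $c$* if there is a holomorphic family $\mathcal K_\varphi\in\mathcal L(Y,Y')$, defined for $\|\varphi\|_{\mathcal D}<\epsilon_0$ and of norm at most $c$, such that
$$(\mathcal Kf)\circ\Phi=\mathcal K_\varphi(f\circ\Phi)\qquad\text{for geometric }\varphi. \tag{3.1}$$

Let $\Sigma=\{|\lambda|\ge1,\ |\arg\lambda|\le3\pi/4\}$. For $\lambda\in\Sigma$ put $E_\lambda=\lambda(\lambda+A)^{-1}P$. For a matrix field $G$, let $E_\lambda^\sharp G$ be the solution $v\in V$ of
$$\lambda\int v\cdot w+a(v,w)=\lambda\int G:\nabla w\qquad(w\in V).$$

**Proposition 3.1.** There are $\epsilon_0$ and $C$, depending only on $\Omega$, such that for all $\ell\in[0,\infty]$ and $\lambda\in\Sigma$ the following operators are deformable:

- $P$ and $E_\lambda$, from $B$ to $B$, with bound $C$;
- $E_\lambda-P$, from $B$ to $L^2$, with bound $C|\lambda|^{-1/4}$;
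- $E^\sharp_\lambda$, from $L^2$ to $B$, with bound $C|\lambda|^{3/4}$.

If $\ell>0$ and $\varphi$ is also small in $C^3_b(\overline\Omega)$, then
$$\|(E_{\lambda,\varphi}-P_\varphi)f\|\le C(1+\ell^{-1})|\lambda|^{-3/4}\|f\|_{H^2}. \tag{3.2}$$

*Proof.* Put $F=(\partial_j\Phi_i)_{ij}$, $J=\det F$ and $\Theta=JF^{-1}$.

**Step 1: the projection.** For $v\in H^1$,
$$\operatorname{div}(\Theta v)=\sum_{i,j}\Theta_{ji}\partial_jv_i,\qquad \partial_k(F^Tv)_j-\partial_j(F^Tv)_k=\sum_i(F_{ij}\partial_kv_i-F_{ik}\partial_jv_i). \tag{3.3}$$
No second derivatives of $\varphi$ occur, so these identities hold for Lipschitz $\varphi$ by mollification. By (F2), the operator $L=Q\Theta+PF^T$ is $I+O(\epsilon_0)$ on both $L^2$ and $H^1$. Therefore
$$P_\varphi=L^{-1}PF^T$$
is bounded and holomorphic on $L^2$, $H^1$ and $B$. Applying $Q$ to $LP_\varphi f=PF^Tf$ shows that $\Theta P_\varphi f\in H$.

For geometric $\varphi$, a change of variables shows that $g\in H$ if and only if $\Theta(g\circ\Phi)\in H$. By duality, $g\in H^\perp$ if and only if $F^T(g\circ\Phi)\in H^\perp$. This gives (3.1) for $P$.

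**Step 2: straightening the constraint.** Define
$$Uv=v+\chi(\Theta-I)v+\mathcal R\big((1-\chi)(\Theta-I)v\big).$$
By (3.3) and (F4), $U=I+O(\epsilon_0)$ on $L^2$ and $H^1$. Also $Uv-\Theta v\in H$, and $Uv=\Theta v$ on $\partial\Omega$ when $v\in H^1$.

Thus $W=U^{-1}$ maps $H$ onto $\{v:\Theta v\in H\}$, and $Ww=\Theta^{-1}w$ on $\partial\Omega$. For geometric $\varphi$, it maps $V$ onto $\{g\circ\Phi:g\in V\}$.

**Step 3: the resolvent.** Let $\nabla_\varphi v=(\nabla v)F^{-1}$, and let $D_\varphi v$ be its symmetric part. Define
$$m_\varphi(v,w)=\int_\Omega J\,Wv\cdot Ww,$$
$$a_\varphi(v,w)=2\int_\Omega J\,D_\varphi Wv:D_\varphi Ww+\ell^{-1}\int_{\partial\Omega}(\Theta^Tn\cdot\Theta^Tn)^{1/2}\,Wv\cdot Ww.$$
Equip $V$ with the norm
$$|v|_\lambda^2=|\lambda|\|v\|^2+\|v\|_1^2+\ell^{-1}\|v\|^2_{L^2(\partial\Omega)}.$$
By (F3), $|\lambda m_0(v,\bar v)+a_0(v,\bar v)|\ge c|v|_\lambda^2$ for $\lambda\in\Sigma$. By Step 2, the form $\lambda m_\varphi+a_\varphi$ differs from $\lambda m_0+a_0$ by at most $C\epsilon_0|v|_\lambda|w|_\lambda$. Both constants are independent of $\ell$ and $\lambda$. So for small $\epsilon_0$ the Lax–Milgram lemma applies uniformly, and the solution operator is holomorphic in $\varphi$.

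Given $f$, put $g=UP_\varphi f\in H$. Let $v\in V$ solve
$$\lambda m_\varphi(v,w)+a_\varphi(v,w)=\lambda m_\varphi(g,w)\qquad(w\in V), \tag{3.4}$$
and set $E_{\lambda,\varphi}f=Wv$. With $r=|\lambda|^{-1/2}$ we get
$$\|v\|+r\|v\|_1\lesssim\|g\|. \tag{3.5}$$

Define $E^\sharp_{\lambda,\varphi}G$ in the same way, with right side $\lambda\int JG:\nabla_\varphi Ww$. In that case $|v|_\lambda\lesssim|\lambda|\|G\|$, so $[v]\lesssim|\lambda|^{3/4}\|G\|$, as required. For both operators, (3.1) is a change of variables in the weak formulation.

**Step 4: the bound in $B$.** Let $f\in H^1$, so that $g\in H\cap H^1$ and $[g]\lesssim[f]$. By (F1), it suffices to show that the solution of (3.4) satisfies
$$\|v\|_B+r^{-1/2}\|v-g\|\lesssim[g]. \tag{3.6}$$
If $\|g\|\le r\|g\|_1$, then $\|g\|\le r^{1/2}[g]$, and (3.6) follows from (3.5).

Otherwise $r\|g\|_1\le r^{1/2}[g]$. Take $k$ from Lemma 2.1. Then $e=v-(g-k)\in V$ satisfies
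$$\lambda m_\varphi(e,w)+a_\varphi(e,w)=\lambda m_\varphi(k,w)-a_\varphi(g-k,w).$$
The boundary term on the right vanishes, because $g-k\in H_0^1$. Hence
$$|e|_\lambda\lesssim r^{-1}\|k\|+\|g-k\|_1\lesssim r^{-1/2}[g].$$
It follows that $\|v-g\|+r\|v-g\|_1\lesssim r^{1/2}[g]$. In particular $[v-g]\lesssim[g]$, which proves (3.6).

**Step 5: proof of (3.2).** Now $L$ is also close to $I$ on $H^2$, so $Wg=P_\varphi f$ is bounded in $H^2$ by $\|f\|_{H^2}$. Integration by parts and the trace inequality give
$$|a_\varphi(g,w)|\lesssim(1+\ell^{-1})\|f\|_{H^2}\,[w]\lesssim(1+\ell^{-1})|\lambda|^{-1/4}\|f\|_{H^2}|w|_\lambda.$$
Since $\ell>0$, we have $g\in V$, and $v-g$ solves (3.4) with right side $-a_\varphi(g,w)$. We conclude using $\|v-g\|\le|\lambda|^{-1/2}|v-g|_\lambda$. ∎

For $0<\tau\le1$, let $\Gamma_\tau$ be the boundary of $\tau^{-1}\Sigma$, oriented upward. Put
$$S(\tau)=e^{-\tau A}P=\frac1{2\pi i}\int_{\Gamma_\tau}e^{\lambda\tau}E_\lambda\frac{d\lambda}\lambda,\qquad S^\sharp(\tau)=\frac1{2\pi i}\int_{\Gamma_\tau}e^{\lambda\tau}E^\sharp_\lambda\frac{d\lambda}\lambda. \tag{3.7}$$
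The same integral of $E_\lambda-P$ gives $S(\tau)-P$. In each case a resolvent bound $C|\lambda|^\theta$ becomes a bound $C\tau^{-\theta}$.

## 4. Analytic spaces

Let $\Psi(x,\zeta)=\exp(\sum_j\zeta_jZ_j)x$ be the time-one flow. It extends holomorphically to $x$ near $\overline{\Omega_4}$ and small $\zeta\in\mathbb C^{d+1}$. There
$$y(\Psi(x,\zeta))=e^{\zeta_0}y(x). \tag{4.1}$$

Fix a small $\epsilon>0$, depending on $\Omega$ and $K$. For $2\le\rho\le3$, let $\mathcal U_\rho$ be the open ball of radius $\epsilon$ in $L^\infty((1,\rho);\mathbb C^{d+1})$. Extend $h\in\mathcal U_\rho$ by zero and put
$$\zeta_h(x)=\int_{y(x)}^\infty h(r)\,dr,\qquad \Phi_h(x)=\Psi(x,\zeta_h(x)).$$
Thus $\zeta_h$ is constant on $\Omega_1$, and $\Phi_h=\mathrm{id}$ on $\Omega^\rho$. The map $h\mapsto\Phi_h-\mathrm{id}\in\mathcal D$ is holomorphic and of size $O(\epsilon)$. Its values are geometric for real $h$.

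**Definition.** $X_\rho$ is the space of $f\in B$ for which $h\mapsto f\circ\Phi_h$ extends from real $h$ to a bounded holomorphic map $\tilde f:\mathcal U_\rho\to B$. We set
$$\|f\|_{\rho,0}=\sup_{h\in\mathcal U_\rho}\|\tilde f(h)\|_B,\qquad \|f\|_{\rho,k}=\sum_{|\alpha|\le k}\|Z^\alpha f\|_{\rho,0},$$
and denote the corresponding Banach spaces by $X^k_\rho$.

The extension is unique, so identities between holomorphic expressions need only be checked for real $h$. The norms increase with $\rho$.

We use only $k\le d+1$. Consequently only finitely many fixed coefficients occur in these norms, each in $C_b^\infty(\overline\Omega)$ and analytic near $\overline{\Omega_4}$. For small $\epsilon$ they are all bounded multipliers on $X_\rho$. All estimates in this section are uniform in $\rho$.

We record the chain rule. Differentiating (4.1) shows that the vectors
$$\partial_{\zeta_j}\Psi-Z_j(\Psi),\qquad (\nabla_x\Psi)Z_j-Z_j(\Psi),\qquad (\nabla_x\Psi)n-e^{\zeta_0}n(\Psi)$$
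are orthogonal to $n(\Psi)$. They vanish at $\zeta=0$. Any vector $v$ orthogonal to $n$ equals $\sum_{k\ge1}v_kZ_k$. Hence
$$
\begin{gathered}
\partial_{\zeta_j}\Psi=\sum_k\mathsf b_{jk}Z_k(\Psi),\qquad (\nabla_x\Psi)Z_j=\sum_k\mathsf c_{jk}Z_k(\Psi),\\
(\nabla_x\Psi)n=e^{\zeta_0}n(\Psi)+\sum_k\mathsf e_kZ_k(\Psi).
\end{gathered}\tag{4.2}
$$
The coefficients are holomorphic in $(x,\zeta)$, and $\mathsf b=\mathsf c=I$ at $\zeta=0$.

**Lemma 4.1.**

(a) Hypothesis (A) implies $\|u_0\|_{3,d+1}\le C(\Omega,K,M)$.

(b) For every $\alpha$, $\|Z^\alpha f\|_{L^\infty(\Omega_1)}\le C_\alpha\|f\|_{\rho,0}$. Also $\|f\|_{L^\infty(\Omega)}\lesssim\|f\|_{\rho,d-1}$.

(c) For $k\in\{d,d+1\}$,
$$\|fg\|_{\rho,k}\lesssim\|f\|_{\rho,k-1}\|g\|_{\rho,k}+\|f\|_{\rho,k}\|g\|_{\rho,k-1}.$$

(d) For $2\le\rho<\rho'\le3$ and $k\le d$,
$$\|f\|_{\rho,k+1}\lesssim(\rho'-\rho)^{-1}\big(\|f\|_{\rho',k}+\|f\|_{H^{k+2}(\Omega^{3/4})}\big).$$

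*Proof.* (a) Let $f=Z^\beta u_0$ with $|\beta|\le d+1$. Then $f\in B$ and $\|Z^\alpha f\|_{B(\Omega_4)}\le C(2K)^{|\alpha|}|\alpha|!$. By Sobolev embedding, such bounds also hold locally uniformly in $\Omega_4$, with $4K$ in place of $2K$. For real $h$, Taylor's formula along the flow therefore gives
$$f\circ\Phi_h=f+\sum_{k\ge1}\frac1{k!}\sum_{|\alpha|=k}\zeta_{h,\alpha_1}\cdots\zeta_{h,\alpha_k}Z^\alpha f.$$
Each product of $k$ components of $\zeta_h$ is supported in $\overline{\Omega_3}$ and has $W^{1,\infty}$ norm at most $(C\epsilon)^k$. For small $\epsilon$ the series converges in $B$, uniformly on $\mathcal U_3$.

(b) Take $h=2\theta\,1_{(3/2,2)}$ with $\theta\in\mathbb C^{d+1}$ small. Then $\Phi_h=\exp(\theta\cdot Z)$ on $\Omega_{3/2}$. Cauchy's inequalities at $\theta=0$ bound every symmetrized product of the $Z_j$, applied to $f$, in $B(\Omega_{3/2})$.

The commutators $[Z_i,Z_j]$ are combinations of the $Z_k$ with smooth coefficients. By induction on $|\alpha|$, every $Z^\alpha f$ is then bounded in $B(\Omega_{3/2})$. Both claims now follow from Lemma 2.2, the first after a cutoff.

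(c) For $j\ge1$ we have $Z_j\zeta_h=0$, so (4.2) gives
$$Z_j\tilde f(h)=\sum_k\mathsf c_{jk}(x,\zeta_h)\,\widetilde{Z_kf}(h).$$
Iterating, $\|\tilde f(h)\|_{B^i}\lesssim\|f\|_{\rho,i}$. Lemma 2.2 then yields $\|fg\|_{\rho,0}\lesssim\|f\|_{\rho,i}\|g\|_{\rho,j}$ for $i+j\ge d-1$.

Now consider a Leibniz term $Z^\alpha f\,Z^\beta g$ with $|\alpha|+|\beta|\le k$. By symmetry assume $|\alpha|\le k-1$. Take $i=k-1-|\alpha|$ and $j=k-|\beta|$, so that $i+j\ge k-1\ge d-1$.

(d) It suffices to treat $k=0$ and apply the result to each $Z^\alpha f$. By (b), $f\in H^1_{\rm loc}(\Omega)$. Let
$$\kappa(y)=(\rho'-\rho)^{-1}\int_y^\infty1_{(\rho,\rho')}(r)\,dr.$$
For $h\in\mathcal U_\rho$ and $|z|<\epsilon$, the function $h+z1_{(\rho,\rho')}e_i$ belongs to $\mathcal U_{\rho'}$. Also $\Phi_h=\mathrm{id}$ wherever $\kappa\ne1$. So for real $h$, (4.2) gives
$$(Z_jf)\circ\Phi_h=\frac1{\rho'-\rho}\sum_i(\mathsf b^{-1})_{ji}(x,\zeta_h)\,\partial_z\tilde f\big(h+z1_{(\rho,\rho')}e_i\big)\Big|_{z=0}+(1-\kappa)Z_jf.$$
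The right side is holomorphic in $h$. Cauchy's inequality in $z$ bounds the sum. The last term has $H^1$ norm at most $C(\rho'-\rho)^{-1}\|f\|_{H^2(\Omega^{3/4})}$. ∎

**Lemma 4.2.** If $u\in H\cap X_\rho^{d+1}$, then $u\cdot\nabla=\sum_{j=0}^dc_jZ_j$, where $\|c_j\|_{\rho,k}\lesssim\|u\|_{\rho,k+1}$ for $k\le d$. Consequently
$$\|u\cdot\nabla u\|_{\rho,d}\lesssim\|u\|_{\rho,d}\|u\|_{\rho,d+1},\qquad |u\cdot n|\lesssim y\,\|u\|_{\rho,d}\ \text{ on }\Omega_1. \tag{4.3}$$

*Proof.* Take $c_j=u_j$ for $j\ge1$, and $c_0=w/y$ with $w=\eta(y-1)\,u\cdot n$. Incompressibility gives
$$\partial_y(u\cdot n)=-\sum_{j,k\ge1}(\delta_{jk}-n_jn_k)Z_ku_j,$$
so $\|\partial_yw\|_{\rho,k}\lesssim\|u\|_{\rho,k+1}$. It remains to prove the Hardy inequality
$$\|w/y\|_{\rho,k}\lesssim\|w\|_{\rho,k+1}+\|\partial_yw\|_{\rho,k} \tag{4.4}$$
for functions $w$ supported in $\overline{\Omega_7}$ with zero trace on $\partial\Omega$.

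Let $k=0$. By (4.1), the extension of $w/y$ is $e^{-\zeta_{h,0}}\tilde w/y$, so only the region $\Omega_1$ needs attention. There the last identity of (4.2) bounds $\partial_y\tilde w$ in $B(\Omega_1)$ by the right side of (4.4). Moreover
$$y^{-1}\tilde w(\sigma,y)=\int_0^1(\partial_y\tilde w)(\sigma,ry)\,dr.$$
By Minkowski's inequality this averaging operator is bounded on $L^2(\Omega_1)$ and $H^1(\Omega_1)$, hence on $B(\Omega_1)$.

For higher $k$ we use induction and the identities
$$Z_0(w/y)=\eta\,(\partial_yw-w/y),\qquad Z_j(w/y)=(Z_jw)/y-(1-\eta)n_jw/y^2\quad(j\ge1).$$
Here $Z_jw$ has zero trace, and $[\partial_y,Z_j]$ is a combination of $\partial_y$ and the $Z_i$. This proves (4.4). Finally, (4.3) follows from Lemma 4.1(b),(c). ∎

**Proposition 4.3.** For $0<\tau\le1$ and $k\le d+1$, uniformly in $\ell$,
$$\|Pf\|_{\rho,k}+\|S(\tau)f\|_{\rho,k}\lesssim\|f\|_{\rho,k},\qquad \|S^\sharp(\tau)G\|_{\rho,k}\lesssim\tau^{-3/4}\|G\|_{\rho,k}, \tag{4.5}$$
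$$\sum_{|\alpha|\le1}\|Z^\alpha(S(\tau)-P)f\|\lesssim\min\Big\{\tau^{1/4}\sum_{|\alpha|\le1}\|Z^\alpha f\|_B,\ \ \mathcal E_\ell(\tau)\|f\|_{H^3}\Big\}, \tag{4.6}$$
$$\|\nabla S(\tau)f\|_{L^\infty(\Omega_1)}\lesssim\tau^{-1/2}\|f\|_{2,0}. \tag{4.7}$$

*Proof of (4.5) and (4.6).* Let $\mathcal K:B\to B$ be deformable with bound $c$, and let $|\alpha|=k$. For small $\xi\in\mathbb R^k$, let $Y_\xi$ be the composition of flows such that
$$f\circ Y_\xi=e^{\xi_1Z_{\alpha_1}}\cdots e^{\xi_kZ_{\alpha_k}}f.$$
The map $\varphi(\xi,h)=Y_\xi\circ\Phi_h-\mathrm{id}\in\mathcal D$ is smooth in $\xi$ and holomorphic in $h$, and has norm less than $\epsilon_0/2$. For real $h$, (3.1) gives
$$(\mathcal Kf)\circ Y_\xi\circ\Phi_h=\mathcal K_{\varphi(\xi,h)}(f\circ Y_\xi\circ\Phi_h).$$
The flows act as strongly continuous groups on $B$. We may therefore differentiate at zero, successively in $\xi_k,\dots,\xi_1$, to get
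$$(Z^\alpha\mathcal Kf)\circ\Phi_h=\sum_{I\subset\{1,\dots,k\}}\Big(\partial_\xi^{I^c}\mathcal K_{\varphi(\xi,h)}\Big)\Big|_{\xi=0}\,\widetilde{Z^{\alpha_I}f}(h). \tag{4.8}$$
Here $\alpha_I$ is the subword indexed by $I$. The right side is holomorphic in $h$. By Cauchy's inequalities in $\mathcal D$, each operator in it has norm $\lesssim c$. Thus $\|\mathcal Kf\|_{\rho,k}\lesssim c\|f\|_{\rho,k}$. Proposition 3.1 and (3.7) now give (4.5).

For (4.6), use (4.8) with $h=0$, $k\le1$ and $\mathcal K=E_\lambda-P$. Regard this operator first as a map $B\to L^2$, and then as a map $H^2\to L^2$ by (3.2). The second choice is allowed because $Y_\xi$ is smooth. Then apply (3.7).

*Proof of (4.7).* Let $\|f\|_{2,0}=1$ and $v=E_\lambda f$. By the above and Lemma 4.1(b), all conormal derivatives of $v$ and $Pf$ are bounded on $\Omega_1$. The pressure gradient $g=\Delta v-\lambda(v-Pf)$ is curl-free and divergence-free, hence harmonic. In local normal coordinates it satisfies
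$$|\partial_\sigma^\beta\partial_y^jg|\le C_{\beta,j}|\lambda|\,y^{-b-j}\qquad\text{for all }\beta,j, \tag{4.9}$$
with $b=2$, and so also with $b=5/2$.

Harmonicity reads $\partial_y^2g=-(\Delta y)\partial_yg-\Delta_{\rm tan}g$. Inserting (4.9) improves the bound by a factor $y$ for every $j\ge2$. Integrating from $y=1$ gives
$$|\partial^\beta_\sigma\partial_yg|\lesssim|\lambda|y^{-b},\qquad |\partial^\beta_\sigma g|\lesssim|\lambda|(1+y^{1-b}).$$
So (4.9) improves from $b=5/2$ to $b=3/2$, and then to $b=1/2$. One more step gives $|g|\lesssim|\lambda|$.

Thus $|\Delta v|\lesssim|\lambda|$. If $\mathfrak j$ is the volume density in normal coordinates, it follows that $|\partial_y(\mathfrak j\,\partial_yv)|\lesssim|\lambda|$. Since $v$ is bounded, every normal interval of length $|\lambda|^{-1/2}$ contains, for each real component of $v$, a point where its $y$-derivative is $O(|\lambda|^{1/2})$. Therefore $|\nabla v|\lesssim|\lambda|^{1/2}$ on $\Omega_1$, and (3.7) gives (4.7). ∎

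## 5. Proof of Theorem 1

Write $N=u\cdot\nabla u$ and $s=d+3$. We solve
$$
\begin{aligned}
u(t)&=S(\nu t)u_0+\int_0^tS^\sharp(\nu(t-t'))(u\otimes u)(t')\,dt'\\
&=S(\nu t)u_0-\int_0^tS(\nu(t-t'))N(t')\,dt'.
\end{aligned}\tag{5.1}
$$
For $u\in H\cap X_\rho^{d+1}$ the two forms agree, by integration by parts and (4.3). Let $C_0\ge1$ bound $S(\tau)$ in (4.5). Let $M_1$ be the bound in Lemma 4.1(a), and put $R=4C_0M_1$.

**Step 1: existence for a time depending on $\nu$.** By Lemma 4.1(c), the norms
$$\|\cdot\|_{\rho,d}+\theta\|\cdot\|_{\rho,d+1},\qquad 0<\theta\le1,$$
are algebra norms, with a constant independent of $\theta$ and $\rho$. By (4.5), the quadratic term in the first line of (5.1) has norm $O(\nu^{-3/4}t^{1/4})$ on bounded continuous functions from $(0,t]$ to this algebra.

The contraction principle gives $t_\nu>0$, independent of $\rho$ and $\theta$, with the following property. A datum in $H$ of norm at most $R$ produces a solution of (5.1) of norm at most $2C_0R$ on $[0,t_\nu]$. It is bounded and has $N\in L^\infty_tL^2$, so it is a solution of (1.1). By uniqueness it does not depend on $\rho$ or $\theta$.

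**Step 2: the interior estimate.** Suppose that $\|u(t)\|_{2,d}\le2C_0R$ on $[0,t_1]$, with $t_1\le1$. We claim that
$$\|u(t)\|_{H^s(\Omega^{3/4})}\le C(R)\qquad(0\le t\le t_1). \tag{5.2}$$
The vorticity equation is
$$(\partial_t+u\cdot\nabla-\nu\Delta)\omega=\mathcal Q(\nabla u),\qquad \mathcal Q(G)=(G^2)^T-G^2. \tag{5.3}$$
Extend $v=(1-\chi)u$ and $\varpi=(1-\chi)\omega$ by zero to $\mathbb M$. By Lemma 4.1(b), $v$ is bounded in $W^{1,\infty}$, and every derivative of $u$ is bounded on the layer $\{1/2\le y\le3/4\}$. Hence
$$\partial_t\varpi+\sum_j\partial_j(v_j\varpi)-\nu\Delta\varpi=\mathcal Q(\nabla v)+f,$$
where $f$ is supported in that layer and bounded in every Sobolev space. The div–curl estimate gives $\|v\|_{H^r}\lesssim\|\varpi\|_{H^{r-1}}+C(R)$ for $1\le r\le s$.

We first check that the norms are finite for fixed $\nu$. We know that $v\in L_t^\infty H^d$. If $v\in L^\infty_tH^r$, then $(\partial_t-\nu\Delta)\varpi\in L_t^\infty H^{r-2}$, and heat smoothing gives $v\in L_t^\infty H^{\min(r+1/2,s)}$. Thus $v\in L_t^\infty H^s$, and $\varpi\in L_t^2H^s\cap H^1_tH^{s-2}$. This justifies the energy estimate in $H^{s-1}$.

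For $|\beta|\le s-1$, the Moser inequalities give
$$\|[\partial^\beta\partial_j,v_j]\varpi\|+\|\partial^\beta\mathcal Q(\nabla v)\|\lesssim\big(\|\nabla v\|_{L^\infty}+\|\varpi\|_{L^\infty}\big)\big(\|v\|_{H^s}+\|\varpi\|_{H^{s-1}}\big).$$
Therefore $\frac d{dt}\|\varpi\|_{H^{s-1}}^2\le C(R)(1+\|\varpi\|^2_{H^{s-1}})$, and (5.2) follows.

**Step 3: the uniform estimate.** For $\gamma\ge1$ put $T=1/(2\gamma)$ and $\mu(\rho,t)=3-\rho-\gamma t$. Define
$$\mathcal N(t_1)=\sup\Big\{\|u(t)\|_{\rho,d}+\mu(\rho,t)^{1/2}\|u(t)\|_{\rho,d+1}:\ 0\le t\le t_1,\ \ 2\le\rho<3-\gamma t\Big\}.$$
Suppose that $t_1\le T$ and $\mathcal N(t_1)\le2C_0R$. By (4.3),
$$\|N(t)\|_{\rho,d}\le C(R)\,\mu(\rho,t)^{-1/2}.$$
By (5.2), $\|N(t)\|_{H^{d+2}(\Omega^{3/4})}\le C(R)$. Lemma 4.1(d) with $\rho'=\rho+\mu/2$ then gives
$$\|N(t)\|_{\rho,d+1}\le C(R)\,\mu(\rho,t)^{-3/2}.$$
We also have
$$\int_0^t\mu(\rho,t')^{-1/2}dt'+\mu(\rho,t)^{1/2}\int_0^t\mu(\rho,t')^{-3/2}dt'\le\frac4\gamma.$$
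The second line of (5.1) and (4.5) therefore yield $\mathcal N(t_1)\le R/2+C(R)/\gamma$. Fix $\gamma$, depending only on $\Omega,K,M$, so that the right side is at most $R$.

Now $\mathcal N(0)\le R$. Suppose that $\mathcal N(t_0)\le R$ for some $t_0<T$. Apply Step 1 at time $t_0$, for each admissible $\rho$, with $\theta=\mu(\rho,t_0)^{1/2}$. This extends $u$ to $t_1=\min(t_0+t_\nu,T)$ with $\mathcal N(t_1)\le2C_0R$. The estimate just proved improves this to $\mathcal N(t_1)\le R$. After finitely many steps we reach $T$.

**Step 4: conclusion.** Since $\mu(2,t)\ge1/2$ on $[0,T]$,
$$\|u(t)\|_{2,d+1}+\|N(t)\|_{2,d}\le C. \tag{5.4}$$
Together with (5.2), Lemma 4.1(b) and (4.3), this proves every assertion except the gradient bound. On $\Omega_1$, the conormal bounds give $|\nabla u|\le C/y$. Applying (4.7) in (5.1) gives $|\nabla u|\le C(\nu t)^{-1/2}$. This proves (1.3). ∎

## 6. Proof of Theorem 2

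We start with an algebraic observation. If $\operatorname{div}u=0$ and all $Z_ju$ are bounded, then
$$|\nabla u|+|\mathcal Q(\nabla u)|\le C(1+|\omega|). \tag{6.1}$$
This is clear for $y\ge1$. On $\Omega_1$ we have $\nabla u=b\otimes n+O(1)$ with $b=\partial_yu$. Taking the trace gives $b\cdot n=O(1)$. Hence $\omega n=b+O(1)$ and $(\nabla u)^2=O(1+|b|)$, which proves (6.1).

**The Euler solution.** Let $u^\nu$ be the solutions from Theorem 1 with datum $u_0^E$ and any fixed $\ell$. By (5.1), (5.4) and (4.6),
$$u^\nu(t)=u_0^E-\int_0^tP(u^\nu\cdot\nabla u^\nu)\,dt'+O_{L^2}(\nu^{1/4}).$$
By the uniform bounds and Ascoli's theorem, a subsequence converges in $C([0,T];C^2_{\rm loc}(\Omega))$. The limit $u^E$ satisfies $\partial_tu^E=-P(u^E\cdot\nabla u^E)$.

By (5.4), (4.5) and lower semicontinuity, $Z^\alpha u^E$ and $Z^\alpha\partial_tu^E$ are bounded in $B$ for $|\alpha|\le1$. Also $u^E$ and all $Z_ju^E$ are bounded, and $|u^E\cdot n|\le Cy$ near the wall. In particular, interior trajectories never reach the wall. Along them, (5.3) with $\nu=0$ and (6.1) give $|\frac d{dt}\omega^E|\le C(1+|\omega^E|)$. So $\omega^E$ is bounded, and by (6.1) so is $\nabla u^E$.

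**Parts 1 and 2.** Define the corrector
$$b(t)=(S(\nu t)-P)u_0^E+\int_0^t\big(S(\nu(t-t'))-P\big)\partial_tu^E(t')\,dt'.$$
By (4.6),
$$\sum_{|\alpha|\le1}\|Z^\alpha b(t)\|\le C\,e(t),$$
where $e(t)=(\nu t)^{1/4}$ in part 1 and $e(t)=\mathcal E_\ell(\nu t)$ in part 2.

The field $u^E+b$ solves the Stokes problem with datum $u_0^E$ and force $\partial_tu^E$. Therefore $w=u-u^E-b$ lies in $C_tH\cap L^2_tV$ and satisfies
$$\partial_tw+\nu Aw=-P\big(u\cdot\nabla w+u\cdot\nabla b+(w+b)\cdot\nabla u^E\big),\qquad w(0)=u_0-u_0^E.$$
By Lemmas 4.2 and 4.1(b), $u\cdot\nabla$ is a combination of the $Z_j$ with bounded coefficients. Hence $\|u\cdot\nabla b\|\le Ce(t)$. Testing with $w$ gives
$$\frac d{dt}\|w\|^2\le C\|w\|^2+Ce(t)^2.$$
Since $e$ is increasing, Gronwall's lemma proves both $L^2$ estimates. Convergence in $L^p$ follows by interpolation with the uniform $L^\infty$ bound.

For the $L^\infty$ estimate, let $\tau=\nu t$ and suppose that $|u-u^E|=\kappa$ at some point. The tangential derivatives of $u-u^E$ are $O(1)$, its normal derivative is $O(\tau^{-1/2})$, and its gradient is $O(1)$ away from the wall. So $|u-u^E|\ge\kappa/2$ on a set of measure at least $c\kappa^d\tau^{1/2}$. Thus
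$$\kappa^{d+2}\tau^{1/2}\lesssim(1+\ell^{-1})^2\tau^{3/2},$$
which is the claim.

**Part 3.** Here $u^E=e^{-y}e_1$ is stationary. Let $g(\tau,y)$ solve the heat equation on the half-line with $g(0,y)=0$ and $g(\tau,0)=e^\tau$. By comparison, $g\ge\operatorname{erfc}(y/(2\sqrt\tau))$. Put $b=g$ if $\ell=0$, and otherwise
$$b(\tau,y)=(1+\ell^{-1})\int_0^\infty e^{-r/\ell}g(\tau,y+r)\,dr.$$
Then $e^{\tau-y}-b$ solves the heat equation with datum $e^{-y}$ and satisfies the slip condition. So $u=(e^{\tau-y}-b)e_1$ with $\tau=\nu t$.

For $y\le\sqrt\tau$, restricting the integral to $r\le\sqrt\tau$ gives
$$b\ge c\min\{1,(1+\ell^{-1})\sqrt\tau\}\ge c\sqrt\tau.$$
The same bound is immediate for $\ell=0$. Since $u-u^E=-be_1+O(\tau)$, both lower bounds follow for small $\tau$. ∎

## 7. Proof of Theorem 3

By Theorem 1, $\omega$ is bounded for $y\ge1/2$, so we work in $\Omega_1$. Let $\mathcal L=\partial_t+u\cdot\nabla-\nu\Delta$ and $f=(1+|\omega|^2)^{1/2}$. By (5.3), (6.1) and convexity, $\mathcal Lf\le C_1f$.

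On functions of $(t,y)$,
$$\mathcal L=\partial_t+(u\cdot n-\nu\Delta y)\partial_y-\nu\partial_y^2,\qquad |u\cdot n-\nu\Delta y|\le C(y+\nu).$$
It follows that $G_1=\delta^{-1}(1+y/\delta)^{-p}$ satisfies $|\mathcal LG_1|\le CG_1$.

Next let $\vartheta'=\nu+Lt^{-1/2}\vartheta$ with $\vartheta(0)=0$, so that $\nu t\le\vartheta\le e^{2L}\nu t$ for $t\le1$. Put $G_2=\vartheta^{-1/2}e^{-y^2/(4\vartheta)}$. We have $\partial_\vartheta G_2=\partial_y^2G_2$ and $\nu y/\vartheta\le t^{-1/2}(1+y^2/\vartheta)$. Hence, for large $L$,
$$\mathcal LG_2\ge t^{-1/2}\Big[L\Big(\frac{y^2}{4\vartheta}-\frac12\Big)-C\Big(1+\frac{y^2}\vartheta\Big)\Big]G_2\ge-Lt^{-1/2}G_2.$$
For large $L'$, the function $G=C_2e^{L'\sqrt t}(1+G_1+G_2)$ therefore satisfies $\mathcal LG\ge C_1G$. Consequently $z=(f-G)_+$ satisfies $\mathcal Lz\le C_1z$ in distributions.

Take $C_2$ large. By (1.3), $z$ vanishes for $y\le\sqrt{\nu t}$ and for $y\ge1/2$, and $z\le C/y$. By the hypothesis on $\omega_0$ and interior continuity, $z\to0$ pointwise as $t\to0$.

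Let $\psi=1-e^{-L''y}$, with $L''$ so large that $\Delta\psi\le0$ on $\Omega_1$. By (1.3), $|u\cdot\nabla\psi|\le C\psi$. Testing with $\psi$ gives
$$\frac d{dt}\int_{\Omega_1}z\psi\le C\int_{\Omega_1}z\psi.$$
The integral tends to $0$ as $t\to0$, by dominated convergence. Hence $z=0$, which proves the theorem. ∎

## 8. The data of [13] satisfy (A)

In [13], $\Omega=\mathbb T\times\mathbb R_+$. The vorticity $\omega_0$ is holomorphic for $|\Im x|<\rho_0$ and $|\Im y|<\sigma_0\min(\Re y,1)$. For some $p>1$ it satisfies there
$$|\omega_0|\le Ce^{-\beta_0\Re y}\big(1+\delta^{-1}(1+\Re y/\delta)^{-p}\big),\qquad\delta=\sqrt\nu.$$
We may assume $p\le5/4$. The velocity is holomorphic and uniformly bounded on the same set [13, Lemmas 5.1 and 5.3, arXiv numbering].

The Sobolev bound in (A) follows from the exponential decay, the Biot–Savart law and interior elliptic estimates. For the analytic bound, apply Cauchy's inequalities in $(x,\log y)$, and express $\partial_yu_0$ through $\omega_0$ and $\partial_xu_0$. For suitable $K$, each $f=Z^\alpha u_0/(K^{|\alpha|}|\alpha|!)$ then satisfies
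$$|f|\lesssim1,\qquad |\nabla f|\lesssim1+\delta^{-1}(1+y/\delta)^{-p}\qquad\text{on }\Omega_4.$$
In (1.2), choose $g=f$ if $r\le\delta$, and $g(x,y)=f(x,\max(y,r))$ if $r>\delta$. With norms taken on $\Omega_4$, this gives
$$r^{-1/2}\big(\|f-g\|+r\|g\|_1\big)\lesssim\begin{cases}(r/\delta)^{1/2},&r\le\delta,\\ r^{1/2}+(\delta/r)^{p-1},&\delta<r\le1.\end{cases}$$
The right side is integrable against $dr/r$, uniformly in $\delta$. So (A) holds with $K$ and $M$ independent of $\nu$.

An $L^2$ limit $u_0^E$ of such data as $\nu\to0$ satisfies (A) by lower semicontinuity. It is Lipschitz, because $\delta^{-1}(1+y/\delta)^{-p}\to0$ for each $y>0$. Theorems 1, 2(1) and 3 therefore apply to all the data considered in [13].
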